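# Asphericity of orbit configuration spaces of surfaces and of the classical elliptic arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the orbit configuration spaces of an orientation-preserving action on an aspherical surface are aspherical, unless possibly the quotient is a sphere with exactly three cone points. The action need not be free. In particular, the elliptic arrangements of types $B_n$ and $D_n$ are $K(\pi,1)$. We also prove Haettel's conjecture on the Artin complex of type $D_n$ for all $n$.

## 1. Introduction

Let a group $G$ act on a connected oriented surface $\Sigma$. All actions in this paper are effective, properly discontinuous and orientation-preserving. The *orbit configuration space* is
$$M_n(\Sigma,G)=\{z\in\Sigma^n : Gz_i\ne Gz_j\text{ for } i\ne j\}.$$

The complement of the arrangement $\mathcal A_n(G,X;T)$ of Bibby and Gadish [BG] is $M_n(X\setminus T,G)$. Its poset of layers is the generalized Dowling poset $\mathcal P_n(G,S,T)$ studied by Paolini [P]. We address the $K(\pi,1)$ problem for these arrangements.

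For free actions on aspherical surfaces, asphericity follows from the Fadell–Neuwirth fibrations [FN]. For non-free actions, forgetting a point is no longer a fibration. Roushon's *Asphericity Conjecture* [R1, R2] predicts that $M_n(\Sigma,G)$ is still aspherical whenever $\Sigma$ is.

### Previous results

The main non-free cases known for all $n$ come from reflection arrangements (see [A1, R2]). In terms of the orbifold $\Sigma/G$, they are:

- the plane with one cone point, which gives the arrangements of $D_n$ and $G(m,m,n)$ (Brieskorn [B], Nakamura [N]);
- the punctured plane with one cone point of order 2, which gives $\tilde B_n$ (Callegaro–Moroni–Salvetti [CMS]);
- the plane with two cone points of order 2, which gives $\tilde D_n$ (Paolini–Salvetti [PS]).

A proof of the $K(\pi,1)$ conjecture for all Artin groups was announced by OpenAI in October 2026, as reported in [HH]. That conjecture concerns complexified real reflection arrangements. It includes neither elliptic arrangements nor general orbifolds, and we do not use it.

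When all cone points have order 2, Allcock [A2] reduces the problem to a CAT(0) conjecture of Charney–Davis type. The Charney–Davis conjecture is open even for braid groups on five strands [HH]. In the opposite direction, Saito [S] has conjectured that the regular orbit spaces of elliptic Weyl groups have nontrivial higher homotopy groups.

### New results

**Theorem A.** *Suppose that $\Sigma\neq S^2$ and that $\Sigma/G$ is not a sphere with exactly three cone points. Then $M_n(\Sigma,G)$ is aspherical for every $n$. The same holds for a sphere with three cone points of equal order, if $n\ge4$.*

In particular, for a connected Riemann surface $X$, the arrangement $\mathcal A_n(G,X;T)$ is $K(\pi,1)$ whenever $T\ne\varnothing$.

**Corollary B.** *For an elliptic curve $E$, the complements*
$$\{z\in E^n: z_i\ne\pm z_j\}\qquad\text{and}\qquad\{z\in E^n: z_i\ne\pm z_j,\ z_i\ne0\}$$
*of the elliptic arrangements of types $D_n$ and $B_n$ are aspherical. So are the regular orbit spaces of the elliptic Weyl groups of types $D_n^{(1,1)}$ and $B_n^{(1,1)}$.*

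Types $A$ and $C$ follow from [FN], so this completes the classical elliptic arrangements. It also answers Saito's question negatively in these types.

For the next statement, subdivide the Artin complex of type $D_n$ by bisecting each edge whose endpoint types are the two fork leaves of the diagram. Order adjacent vertices by type: first along the long arm towards the branch node, then the midpoints, then the two fork types.

**Theorem C (Haettel's conjecture).** *For all $n\ge3$, this poset is bowtie free and upward flag.*

This is Conjecture 2.17 of [GH]. Huang [Hu] proved it for $n=3,4$.

We do not settle the remaining spheres with three cone points, non-orientable quotients, or elliptic arrangements of exceptional type.

### Method and credits

Cutting the orbifold along arcs or curves gives a poset model of the universal cover (§3). It is contractible if its links have a Helly property (§2). That criterion is due to Haettel [Ha1, Ha2], and the gates we use are closely related to the bi-Helly graphs of [HH].

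The main work is to verify the Helly property. For a disc without cone points we extend the cut-curve argument of Crisp and McCammond (see [Ha1]). At a cone point we use a rotation-number argument (§4). For pieces bounded by closed curves, we realize the link at infinity of a second poset model (§5).

## 2. Helly posets

A poset is *Helly* if it has a least element $0$, its chains have bounded length, and every finite subset whose elements pairwise have upper bounds has a join. Finite products of Helly posets are Helly.

A poset $X$ with chains of bounded length is *locally Helly* if ${\uparrow}x=\{y\ge x\}$ and $({\downarrow}x)^{\rm op}$ are Helly for all $x$.

Let $\mathcal G(X)$ be the bipartite graph with two vertices $x^\uparrow,x^\downarrow$ for each $x\in X$, and an edge between $x^\uparrow$ and $y^\downarrow$ whenever $x\le y$. Its walks are the zigzags $\cdots\le x_1\ge x_2\le\cdots$, with equalities allowed. Write $d$ for its metric. We order the set of neighbours of a vertex by
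$$N(x^\uparrow)={\uparrow}x,\qquad N(x^\downarrow)=({\downarrow}x)^{\rm op}.$$

In this section, $X$ is connected, simply connected and locally Helly.

**Proposition 2.1.** *$X$ is contractible. If $d(\xi,\eta)\ge2$, the neighbours of $\xi$ that are closer to $\eta$ form an up-set of $N(\xi)$ with a least element, called the gate.*

*Proof.* We use the following remark. Suppose that in a connected poset with chains of bounded length, any two elements with a common lower bound have a common upper bound. Then there is a greatest element, since for $m$ maximal the set ${\downarrow}m$ is also closed upwards.

Call a poset map $f:B\to X$ a *lower chart* if it maps every ${\downarrow}b$ isomorphically onto ${\downarrow}f(b)$, and every component of every $f^{-1}({\downarrow}y)$ has a greatest element. Define *upper charts* dually. The inclusion ${\downarrow}o\to X$ is a lower chart, by the remark and the existence of joins in the sets ${\uparrow}x$.

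Given a lower chart, put
$$B'=\{(y,\kappa): \kappa\text{ is a component of }f^{-1}({\downarrow}y)\},$$
with $(y,\kappa)\le(y',\kappa')$ if $y\le y'$ and $\kappa\subset\kappa'$. The projection $f':B'\to X$ is an isomorphism on principal up-sets. The map $b\mapsto(f(b),[b])$ embeds $B$ in $B'$. It has the right adjoint $(y,\kappa)\mapsto\max\kappa$, so it is a homotopy equivalence.

We claim that $f'$ is an upper chart. Suppose $(y_1,\kappa_1),(y_2,\kappa_2)\in f'^{-1}({\uparrow}w)$ have an upper bound $(z,\kappa)$. Put $g=\max\kappa$ and $g_j=\max\kappa_j$. In ${\downarrow}z$, the elements $y_1,y_2,f(g)$ have the pairwise lower bounds $w,f(g_1),f(g_2)$. So they have a common lower bound, which lifts to some $b\le g$.

The lift of $y_j\wedge f(g)$ to ${\downarrow}g$ lies above both $b$ and $g_j$, so $b\in\kappa_j$. Thus $(y_1\wedge y_2,[b])$ is a common lower bound of our two elements in $f'^{-1}({\uparrow}w)$. The dual of the remark proves the claim.

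Alternating this construction with its dual gives contractible posets ${\downarrow}o=B_1\subset B_2\subset\cdots$. Their union maps to $X$ isomorphically on all principal up-sets and down-sets. This map is a covering, hence an isomorphism, and $X$ is contractible.

Now $B_k\subset X$ is the set of endpoints of walks of length $k$ from $o^\downarrow$. For odd $k$ and $y\in B_{k+1}$, the down-set ${\downarrow}y\cap B_k$ has exactly one component, so it has a greatest element. This and the dual statements give the gates. ∎

A *ray* is an infinite walk $\rho(0),\rho(1),\dots$ in $\mathcal G(X)$. Two rays are *adjacent* if $\rho(t)$ and $\rho'(t)$ are adjacent for all $t$.

A geodesic ray $\sigma$ has a *Busemann function* $\beta(\xi)=\lim_t\,(d(\xi,\sigma(t))-t)$. The limit is attained, and $\beta$ changes by $\pm1$ along each edge. The neighbours of $\xi$ at which $\beta$ is smaller form an increasing union of principal up-sets of $N(\xi)$. Since chains have bounded length, they form a principal up-set. We call its least element the gate of $\beta$ at $\xi$.

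A step or a ray *descends* $\beta$ if $\beta$ decreases at each step. A ray eventually descends $\beta$ exactly when the nondecreasing sequence $\beta(\rho(t))+t$ is bounded.

Fix a finite set $\mathcal B$ of Busemann functions.

**Lemma 2.2.** *If $\rho$ descends $\mathcal B$, then every neighbour of $\rho(0)$ starts a ray that is adjacent to $\rho$ and descends $\mathcal B$. Hence every vertex starts a ray that descends $\mathcal B$ and is joined to $\rho$ by a finite chain of adjacent rays.*

*Proof.* By symmetry, let $\rho$ begin with $x_0^\uparrow,x_1^\downarrow,x_2^\uparrow$, and let the neighbour be $y^\downarrow$. By induction it suffices to find a common neighbour of $y^\downarrow$ and $x_1^\downarrow$ at which every $\beta\in\mathcal B$ is smaller than at $y^\downarrow$.

If $\beta(y^\downarrow)=\beta(x_1^\downarrow)+2$, any common neighbour works for $\beta$. The remaining functions form a set $\mathcal B'$ on which $\beta(y^\downarrow)=\beta(x_1^\downarrow)$. Let $g$ be the join of their gates at $x_0^\uparrow$. Then $g\le x_1,y$, and $\beta(g^\downarrow)=\beta(x_1^\downarrow)$ for $\beta\in\mathcal B'$.

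Let $h_\beta$ be the gate of $\beta\in\mathcal B'$ at $x_1^\downarrow$. The $h_\beta$ have the common lower bound $x_2$. Each $h_\beta$ also has a common lower bound with $g$, namely any $\beta$-descending neighbour of $g^\downarrow$. So some $z$ lies below $g$ and all the $h_\beta$, and $z^\uparrow$ is the required vertex. ∎

**Lemma 2.3.** *Suppose any two functions in $\mathcal B$ are descended by a common ray. Then there is a ray $\rho$ descending $\mathcal B$ with the following property. Any Busemann function that $\rho$ eventually descends is eventually descended by every ray that starts at $\rho(0)$ and descends $\mathcal B$.*

*Proof.* By Lemma 2.2, at each vertex $\xi$ the gates of $\mathcal B$ are pairwise bounded in $N(\xi)$. Let $L\xi$ be their join, which is the least $\mathcal B$-descending neighbour. Take $\rho(t)=L^t\xi_0$ for any $\xi_0$.

For a Busemann function $\beta$ put
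$$f(\xi)=\lim_t\,(\beta(L^t\xi)+t)\in\mathbb Z\cup\{\infty\}.$$
Then $f\ge\beta$ and $f(L\xi)=f(\xi)-1$.

Suppose $x_1\le x_2$, and let $\zeta_1,\zeta_2$ be corresponding vertices with the same arrow and the same $\mathcal B$-values. We have $N(x_2^\uparrow)\subset N(x_1^\uparrow)$ and $N(x_1^\downarrow)\subset N(x_2^\downarrow)$. By induction, $L^t\zeta_1\le L^t\zeta_2$ in $X$ for all $t$. So $L^t\zeta_1$ is adjacent to $L^{t+1}\zeta_2$ for one parity of $t$, and $L^t\zeta_2$ is adjacent to $L^{t+1}\zeta_1$ for the other. Hence $f(\zeta_1)=f(\zeta_2)$.

Apply this to $L\xi$ and any $\mathcal B$-descending neighbour of $\xi$. It shows that $f$ drops by 1 along every $\mathcal B$-descending step. Therefore $\beta(\rho'(t))+t\le f(\xi_0)$ for every $\mathcal B$-descending ray $\rho'$ from $\xi_0$. ∎

## 3. The poset of a splitting

Let $\Gamma$ act on a contractible surface $H$, possibly with boundary. Let $M=M_I(H,\Gamma)$, with points indexed by a finite set $I$, and let $\tilde M$ be its universal cover. Everything in this section also applies to finite products of such spaces, and commutes with products.

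A *splitting* is a locally finite invariant family of disjoint *bands* $F_e\times[0,1]$. Each $F_e$ is either a properly embedded arc or a line covering a simple closed curve, and its image avoids the cone points. We require the complementary *pieces* to be coloured black and white, invariantly, so that each band joins the two colours.

Collapsing pieces to vertices and bands to edges gives an equivariant map $\pi$ from $H$ to a tree $\mathbb T$. We order the vertices of $\mathbb T$ by putting the black end of each edge below its white end. We use the following standard fact about surfaces.

**(E)** *If $R$ is a piece or a band, with stabilizer $\Gamma_R$, then $H$ can be compressed into $R$ by a $\Gamma_R$-equivariant isotopy of embeddings which map $R$ into itself.*

For a point $p\in|\mathbb T|^I$, define the *localization*
$$M^p=\{z\in H^I: z_i\ne\gamma z_j\text{ whenever }i\ne j,\ \gamma\in\Gamma,\ p_i=\gamma p_j\}\supset M.$$
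A *cluster* of $p$ is a maximal set $J$ of indices whose $p_i$ lie in one orbit. After translating coordinates by elements of $\Gamma$, the space $M^p$ is a product over the clusters of spaces $M_J(H,\Gamma_R)$.

Give each point of $H$ a height: $0$ on black pieces, $1$ on white pieces, and the band coordinate on bands. Let $z\in M$, and let $s\in(0,1)$ differ from the heights of all the $z_i$. The *rounding* of $z$ at the threshold $s$ is obtained by moving each $\pi(z_i)$ that lies inside an edge to the black end if its height is below $s$, and to the white end otherwise.

For a tuple $p$ of vertices, let $U_p\subset M$ be the open set of configurations having $p$ as a rounding. These sets cover $M$. A family of them intersects exactly when the tuples form a chain. The set $U_p$ is the same whether it is formed in $M$ or in $M^p$.

For a chain $\sigma$ of tuples with barycentre $\bar\sigma$,
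$$\bigcap_{q\in\sigma}U_q\hookrightarrow M^{\bar\sigma}\quad\text{is a homotopy equivalence.}\tag{1}$$
To see this, record a threshold for each $q\in\sigma$, which is a contractible choice. Then rescale the band coordinate to put the thresholds in fixed places. What remains is a product of configuration spaces of slightly enlarged pieces and of sub-bands, and (E) applies.

Let $X=X(M)$ be the set of components of the preimages of the $U_p$ in $\tilde M$. A component $x$ over $U_p$ has *position* $p(x)=p$. Put
$$x\le y\iff p(x)\le p(y)\ \text{ and }\ x\cap y\ne\varnothing.$$
Write $X^p=X(M^p)$, and let $\lambda_p$ denote the maps induced by a lift of $M\subset M^p$ to universal covers.

Finally, let $S$ be a piece, and let $F$ be the union of the arcs or lines along which bands are attached to it. Let $S^+$ be $S$ with a collar attached along $F$. Split $S^+$ so that $S$ is black and each component of the collar consists of a band followed by a white piece. Define
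$$Q_J(S,F)=X(M_J(S^+,\Gamma_S)).$$

**Lemma 3.1.**

1. *$X$ is a poset. If all the spaces $M_J(S,\Gamma_S)$ of the pieces are aspherical, then $X\simeq\tilde M$.*
2. *For $p=p(x)$, the map $\lambda_p$ is an isomorphism from ${\uparrow}x$ to ${\uparrow}\lambda_px$ and from ${\downarrow}x$ to ${\downarrow}\lambda_px$.*
3. *${\uparrow}x$ is the product of the posets $Q_J(S,F)$ over the black clusters of $p$. Likewise $({\downarrow}x)^{\rm op}$ is their product over the white clusters.*

*Proof.* The equivalence (1) factors through $M$. So every component in $\tilde M$ over $\bigcap_{q\in\sigma} U_q$ is a universal cover of that set. In particular, $x$ maps homeomorphically onto the unique element of $X^p$ of position $p$.

Let $q$ be comparable to $p$. Then $(M^p)^q$ is the localization of $M$ at the midpoint of $p$ and $q$. Applying (1) to $M$ and to $M^p$ shows that $U_p\cap U_q\to U_q(M^p)$ is a homotopy equivalence. Hence the components over $U_p\cap U_q$ inside $x$ correspond bijectively to the elements of $X^p$ of position $q$.

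This bijection factors through a surjection onto the set of $y\in X$ of position $q$ that meet $x$. So each $x\cap y$ is connected, and $\lambda_p$ is a bijection on these elements $y$.

Next fix $y\in X$. After recording the threshold and rescaling, $y$ becomes a product $(0,1)\times\tilde U^{\rm black}\times\tilde U^{\rm white}$. Membership in an element $x<y$ is a condition on the white factor only. Membership in an element $z>y$ is a condition on the black factor only.

By induction, $x_0\cap\dots\cap x_r$ is therefore nonempty and connected whenever $x_0<x_1<\dots<x_r$. So $\le$ is transitive, and the order complex of $X$ is the nerve of the cover of $\tilde M$ by the elements of $X$. Under the asphericity assumption these intersections are contractible, using [FN] for the bands. The nerve theorem gives the first assertion.

The orders on ${\uparrow}x$ and ${\downarrow}x$ are now determined by intersections inside $x$, which gives the second assertion. The product decomposition of $M^p$ gives the third. ∎

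Together with Proposition 2.1, this gives the following criterion.

**Corollary 3.2.** *If every $M_J(S,\Gamma_S)$ is aspherical and every $Q_J(S,F)$ is Helly, then $X$ is contractible and locally Helly, and $M$ is aspherical.*

## 4. Discs

**Theorem 4.1.** *Let $S$ be a closed disc. Then $M_J(S,\Gamma_S)$ is aspherical and $Q_J(S,F)$ is Helly in both of the following cases.*

*(a) $\Gamma_S$ is trivial, and $F$ is a finite union of disjoint boundary arcs.*

*(b) $\Gamma_S=\mathbb Z/m$ acts by rotations, and $F$ is one orbit of disjoint boundary arcs.*

Let $D=S/\Gamma_S$, with interior marked points indexed by $J$, and write $F$ also for its image in $D$. A *pocket* $\delta$ is a union of disjoint closed discs, one for each arc of $F$. Each disc meets $\partial D$ exactly in its arc and has no marked point on its boundary. We take pockets up to isotopy and order them by inclusion.

### Proof of (a)

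Asphericity is [FN]. The pure braid group $P$ acts transitively on the pockets with a given distribution of marked points, and likewise on nested pairs of pockets. The stabilizer $P_\delta$ is the product of the pure braid groups of the parts of $D$ cut out by $\delta$. This is $\pi_1U_p$ for the corresponding position $p$. So $Q_J(S,F)$ is the poset of pockets.

Give the interior of $D$ a complete hyperbolic metric with cusps at the marked points and ideal boundary $\partial D$. Represent pockets by discs with geodesic frontiers, collapsing an empty disc to its arc of $F$. Disjoint or nested discs then have disjoint or nested representatives.

Take finitely many pairwise bounded pockets. Their discs attached to different arcs of $F$ are disjoint. For each arc, take the union of the discs attached to it, and fill in the complementary components that miss $\partial D$. The result is a pocket, and it is contained in every upper bound. So it is the join. ∎

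### Proof of (b)

**A model for the poset.** We let the cone point $o$ move, as in Brieskorn's fibration [B]. Consider the pairs consisting of a configuration $(x_j)_{j\in J}$ and a point $o$ in the interior of $D$. Give this space an orbifold structure of order $m$ along each locus $o=x_j$.

Projection to $o$ is a bundle over a contractible base, with fibre the interior of the orbifold $M_J(S,\Gamma_S)/\Gamma_S^J$. Projection to $(x_j)$ is a bundle whose fibre is the disc with a cone point of order $m$ at each *marked point*. This proves asphericity. It also identifies the orbifold fundamental group with $W\rtimes P$, where
$$W=\mathbb Z/m*\dots*\mathbb Z/m$$
is the group of the second fibre. We base $W$ at a point $\ast\in\partial D\setminus F$.

Let $W_\delta\le W$ be the subgroup carried by $D\setminus\delta$. The group $W\rtimes P$ is transitive on the elements of $Q_J(S,F)$ with a given set of points in the collar. It is also transitive on comparable pairs with given such sets. The stabilizer of a standard element is the group of motions that preserve its pocket $\delta$ and keep $o$ outside it, which is $W_\delta\rtimes P_\delta$. Hence
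$$Q_J(S,F)=\{(\delta,wW_\delta)\},$$
where $(\delta,wW_\delta)\le(\delta',w'W_{\delta'})$ if and only if $\delta\le\delta'$ and $wW_\delta\supset w'W_{\delta'}$.

Write the interior of $D$ as $\mathbb H^2/W$, with ideal boundary $\partial D$, and identify $D$ conformally with the unit disc in $\mathbb C$. Make the frontiers of pockets geodesic. They remain simple arcs that avoid the cone points. Indeed, their lifts have unlinked endpoints, and no rotation reverses a lift because the two endpoints of $F$ are distinct.

An element $a=(\delta_a,wW_{\delta_a})$ determines a component $R_a\subset\mathbb H^2$ of the preimage of $D\setminus\delta_a$. It is an open convex set bounded by disjoint geodesics. The coset is the set of lifts of $\ast$ on its ideal boundary.

Elements with a common upper bound share a lift of $\ast$. Conversely, suppose finitely many regions $R_a$ share a lift of $\ast$. Let $\Omega$ be the component of $D\setminus\bigcup\delta_a$ containing $\ast$, so that $D\setminus\Omega$ is the join of the $\delta_a$. The set $\bigcap R_a$ is convex, hence connected, so it is a single component of the preimage of $\Omega$. The intersection of the cosets is therefore a single coset of $W_{\bigvee\delta_a}$, and the elements have a join.

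It remains to prove the following statement. Larger families then follow by repeatedly replacing two elements with their join.

> If $R_a,R_b,R_c$ pairwise share lifts of $\ast$, then all three share one.

Write $\Omega_{ab}$ for the component of $D\setminus(\delta_a\cup\delta_b)$ containing $\ast$. We have just seen that $R_a\cap R_b$ projects onto $\Omega_{ab}$.

**Step 1: $R_a\cap R_b\cap R_c\ne\varnothing$.**

Fix an argument for the inward normal at $\ast$. Let $q$ lie on the frontier of $\delta_a$. Consider the smooth simple arcs through $D\setminus\delta_a$ that leave $\ast$ along this normal and end transversally at $q$. Continue the argument of the tangent vector along such an arc.

All these arcs are isotopic, since the closure of $D\setminus\delta_a$ is a disc. So there is a single argument $\theta_a(q)\in\mathbb R$ of the normal pointing into $\delta_a$ that lies at distance less than $\pi/2$ from the final argument of every such arc. The function $\theta_a$ is continuous.

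Suppose the frontiers of $\delta_a$ and $\delta_b$ cross at a corner $q$ of $\Omega_{ab}$. Then one arc serves for both pockets, so
$$|\theta_a(q)-\theta_b(q)|<\pi.\tag{2}$$

Now assume the triple intersection is empty. Choose a point in each pairwise intersection. These three points span a geodesic triangle whose sides lie in $R_a$, $R_b$ and $R_c$ respectively. By Sperner's lemma, the three regions do not cover the triangle.

Exactly one boundary geodesic of each region cuts the triangle, because that region contains one side and omits the opposite vertex. So the uncovered set $\Delta$ is a geodesic triangle, possibly reduced to a point, with one side on the boundary of each region.

Travel once counterclockwise around $\partial\Delta$, following the inward normal and turning it through the exterior angle at each corner. Project this vector to $\mathbb C$. Along the sides, its argument varies as $\theta_a$, $\theta_b$ or $\theta_c$ does.

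A corner where we pass from the $a$-side to the $b$-side is a corner of $R_a\cap R_b$, so (2) applies. There $\theta_b-\theta_a$ is congruent modulo $2\pi$ to the exterior angle, which lies in $(0,\pi)$. By (2) the two are equal. So the three functions $\theta$ fit together into a continuous argument along the whole circuit, and the total change of argument is $0$.

However, the projection $\mathbb H^2\to D\subset\mathbb C$ is holomorphic. By the argument principle, the total change is $2\pi(1+k)$, where $k\ge0$ counts its critical points in $\Delta$ with multiplicity. If $\Delta$ is a point, the change is the sum $2\pi$ of the three exterior angles. This is a contradiction.

**Step 2: the triple intersection reaches a lift of $\ast$.**

Take $\tilde q\in R_a\cap R_b\cap R_c$. Its image $q$ lies in $\Omega_{ab}\cap\Omega_{bc}\cap\Omega_{ac}$.

On each of the discs $\delta_a,\delta_b,\delta_c$, choose a branch of $\log\frac{z-q}{z-\ast}$, with all three branches agreeing on $F$. The branches on $\delta_a$ and $\delta_b$ agree on $\delta_a\cap\delta_b$. Indeed, both are restrictions of one branch defined on the complement of a simple arc from $q$ to $\ast$ in $\Omega_{ab}$. The same holds for the other two pairs.

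So there is a continuous logarithm on $\delta_a\cup\delta_b\cup\delta_c$. By Eilenberg's separation criterion, this compact set does not separate $q$ from $\ast$ in the Riemann sphere. Take a path from $q$ to $\ast$ that avoids it. Stop the path when it first meets $\partial D$, and continue along $\partial D\setminus F$ to $\ast$. The lift of this path from $\tilde q$ stays in all three regions and reaches a lift of $\ast$. ∎

### Proof of Theorem C

Take $m=2$ and $|J|=n$. Let $S^+$ be a rectangle centred at $0\in\mathbb C$, with collars at its left and right ends. By scaling, $M_J(S^+,\pm1)$ is homotopy equivalent to the complement of the $D_n$ arrangement.

A nonzero position is a nonempty set $K\subset J$ together with signs $\epsilon_i$ for $i\in K$. The corresponding set $U_p$ is identified, up to homotopy and compatibly with intersections, with
$$\{\epsilon_i\operatorname{Re}z_i>0\ \text{ and }\ \epsilon_i\operatorname{Re}z_i>|\operatorname{Re}z_j|\quad\text{for } i\in K,\ j\notin K\}.$$
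This condition says that $\operatorname{Re}z$ lies in the cone over the open star of the vertex $\sum_{i\in K}\epsilon_ie_i$ of the Coxeter complex of type $B_n$. That complex is the bisected Coxeter complex of type $D_n$.

The Artin complex is the nerve of the components, in the universal cover, of the preimages of the open stars of the Coxeter complex [D]. So $Q_J(S,F)\setminus\{0\}$ is the poset of Theorem C, ranked by $|K|$. The Helly property implies that it is bowtie free and upward flag. ∎

## 5. Pieces bounded by closed curves

**Theorem 5.1.** *Let an infinite group $\Gamma$ act cocompactly on a contractible surface $H_0$ with nonempty boundary. Then $M_I(H_0,\Gamma)$ is aspherical, and $Q=Q_I(H_0,\partial H_0)$ is Helly.*

An element of $Q$ describes a way of moving some of the points into the boundary collars. Letting those points run along the collars forever produces a ray in a second poset $X$. We will construct joins among such rays using §2, and show that they come from $Q$.

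### 5.1. Setup

Cut $H_0/\Gamma$ along arcs into discs of two kinds:

- discs with one cone point, meeting one band;
- discs with no cone point, meeting at least two bands.

This amounts to thickening a spine whose leaves are the cone points. Subdivide the spine to make it bipartite. Let $H=H_0^+$ be $H_0$ with its boundary collars, and extend the arcs straight across the collars.

From now on, $\pi,\mathbb T,U_p$ and $X$ refer to this splitting by arcs and to $M=M_I(H,\Gamma)$. By Theorem 4.1 and Corollary 3.2, $M$ is aspherical, and $X$ is contractible and locally Helly. The same holds for each $M^p$ and $X^p$. This proves the first assertion of the theorem.

The tree $\mathbb T$ is locally finite and has no leaves. The group $\Gamma$ acts on it properly, with trivial edge stabilizers. Each boundary component $\ell$ of $H$ projects to a geodesic line in $\mathbb T$, also written $\ell$, and we give it the boundary orientation. Each oriented edge of $\mathbb T$ lies on exactly one of these oriented lines.

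The *type* $\tau$ of an element $a\in Q$ consists of a set $K=K(a)\subset I$ and a boundary line $\ell_i$ for each $i\in K$. Let
$$V_\tau=C_\tau\times M_{I\setminus K}(H_0,\Gamma)\subset M,$$
where $C_\tau$ is the space of configurations in which each $z_i$, $i\in K$, lies in the component of $H\setminus H_0$ at $\ell_i$.

The elements of $Q$ of type $\tau$ are identified with the components of the preimage of $V_\tau$ in $\tilde M$. We have $a\le b$ when the following holds. Some configuration in $b$ has the points of $K(a)$ further out in the collars than the other points of $K(b)$, and pushing those other points into $H_0$ gives a configuration in $a$. The pushing can be done by an isotopy that preserves $\pi$.

Put
$$Y_a=\{x\in X: x\cap a\ne\varnothing\},\qquad Q_x=\{a\in Q:x\in Y_a\}.$$
The same definitions in $M^p$ give a set $Q^p$, a map $\lambda_p:Q\to Q^p$, and subsets $Y_{\lambda_pa}\subset X^p$.

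**Lemma 5.2.** *The inclusion of $a$ induces a poset isomorphism*
$$X(C_\tau)\times X(M_{I\setminus K}(H_0,\Gamma))\cong Y_a .$$
*There is an order-preserving retraction $r_a:X\to Y_a$. It preserves the position of $x$ whenever $p_i(x)\in\ell_i$ for all $i\in K$. The same statements hold in $X^p$.*

*Proof.* Let
$$C'=\{z\in H^K:z_i\ne\gamma z_j\text{ whenever }i\neq j,\ \ell_i=\gamma\ell_j\}.$$
For the $i$-th coordinate of $C'$, use only the bands that meet $\ell_i$. This replaces $\mathbb T$ by its nearest-point retract $\ell_i$.

The inclusions $V_\tau\subset M\subset C'\times M_{I\setminus K}(H,\Gamma)$ induce poset maps. By (E), their composite is a homotopy equivalence, and it restricts to one on every intersection of sets $U_q$. So it induces an isomorphism of posets. This gives both the embedding and the retraction. The proof is unchanged when $\Gamma$ is replaced by the stabilizers that occur in $M^p$. ∎

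**Lemma 5.3.** *Let $x\in X$ have position $p$, and let $y$ be comparable to $x$.*

1. *$\lambda_p$ maps $Q_x$ bijectively onto the set of elements of $Q^p$ whose lines $\ell_i$ pass through $p_i$.*
2. *$Q_x$ is isomorphic to the product, over the clusters of $p$, of the posets $Q_J(S,S\cap\partial H)$. In particular it is Helly.*
3. *If $a\in Q_x$ and $\lambda_py\in Y_{\lambda_pa}$, then $y\in Y_a$.*
4. *Localization at the midpoint of $p(x)$ and $p(y)$ is injective on $Q_x\cap Q_y$.*

*Proof.* Let $\tau$ be a type whose lines pass through $p$. The components over $V_\tau\cap U_p$ inside $x$ are the elements of type $\tau$ in the product in the second assertion. They map onto the elements of type $\tau$ in $Q_x$.

By (1), the inclusions $U_p\to M^p$ and $V_\tau\cap U_p\to V_\tau(M^p)$ are homotopy equivalences. So these components map bijectively to the elements of type $\tau$ in $Q^p$. The same argument, applied to the configurations that witness a relation $a\le b$, shows that the orders agree. With Theorem 4.1, this proves the first two assertions.

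The third assertion follows from Lemma 3.1(2), applied to both $M$ and $V_\tau$.

For the fourth, Lemma 5.2 shows that every $a\in Q_x\cap Q_y$ meets $x\cap y$. Now repeat the first argument with $U_p\cap U_{p(y)}$ in place of $U_p$. ∎

### 5.2. The element carried by a ray

In a step of a walk, the index $i$ *advances* along $\ell$ if $p_i$ moves forward by one edge of $\ell$. A walk *carries* $a$ if it lies in $Y_a$ and every $i\in K(a)$ advances along $\ell_i$ at every step.

In $X(C_\tau)$, an element whose coordinates all have the same colour admits exactly one step that advances all of them. Two such steps agree with an automorphism of $X(C_\tau)$, obtained by sliding the collars forward by two pieces. Consequently:

**(F)** *Any two rays in $\mathcal G(X(C_\tau))$ that advance all coordinates at every step stay at bounded distance from each other.*

**Lemma 5.4.** *Consider a finite walk in $X$, or in $X^p$, with both ends in $Y_a$. If every $i\in K(a)$ advances along $\ell_i$ at every step, then the walk carries $a$.*

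*Proof.* We may assume $K(a)\ne\varnothing$. Let the walk be $x_0\le x_1\ge\cdots$, of length $L$; the other case is dual. By induction it suffices to show $x_1\in Y_a$.

Write $r_a(x_t)=(\alpha_t,\omega_t)$, using Lemma 5.2. Extend the sequence $\alpha_t$ by two advancing steps, and accordingly extend the given walk to $(\alpha_{L+2},\omega_L)$.

There is a second walk with the same ends, namely $(\alpha_t,\omega_{t-2})$, where $\omega_{-2}=\omega_{-1}=\omega_0$. Both walks are geodesics, because the coordinates in $K(a)$ travel a distance $L+2$.

Let $g$ be the gate at $x_0$ towards the common end. Then $g\le x_1$ and $g\le(\alpha_1,\omega_0)$. Also $g$ must advance all coordinates in $K(a)$. So $g=(\alpha_1,\omega_0)$.

At $g$, every coordinate in $K(a)$ is white. By Lemma 3.1(3), ${\uparrow}g\subset Y_a$. Hence $x_1\in Y_a$. ∎

**Lemma 5.5.** *For every ray $\rho$ in $\mathcal G(X)$, there is a greatest element $u(\rho)\in Q$ that $\rho$ eventually carries.*

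*Proof.* Consider one step from $x$ to $y$, and let $R$ be the set of elements that it carries. Each moving point crosses a band and advances along exactly one of the two boundary sides of that band. All points crossing the same band use the same side.

By the product description of $x\cap y$, an element of $R$ is a choice of pockets in these bands, attached along those sides. Under Lemma 5.3(2), $R$ is therefore the set of elements of $Q_x$ below a single element, the one that takes all the points in those bands. The same holds in $Q_y$.

So any $a,b\in R$ have a join in $Q_x$, and it is their least upper bound in $R$. Their join in $Q_y$ is the same element. It follows that a walk carrying $a$ and $b$ carries one common upper bound of them. Every ray carries $0$, and chains in $Q$ have bounded length, so the lemma follows. ∎

**Lemma 5.6.** *Let $\rho,\rho'$ be adjacent rays, and suppose $\rho$ eventually carries $a$. Let $p(t)$ be the position of $\rho'(t)$. Then $\rho'$ eventually carries an element $a'$ of the same type as $a$, and $\lambda_{p(t)}a'=\lambda_{p(t)}a$ for all large $t$.*

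*Proof.* We may assume $a\neq 0$. Suppose a point runs along a line of $\mathbb T$ at unit speed. Any path of speed at most 1 either eventually runs along the same line in the same direction at unit speed, or its distance from the point tends to infinity. This follows by considering the Busemann function of the line.

In particular, along $\rho'$ each $i\in K(a)$ eventually advances along $\ell_i$ at every step. Call an index *fast* if, along $\rho'$, it eventually advances along some fixed boundary line at every step. Choose $t_0$ such that, from time $t_0$ on, $\rho$ carries $a$ and all fast indices advance at every step.

For $i\in K(a)$, $j\ne i$ and $\gamma\in\Gamma$, put
$$D_{ij\gamma}(s)=d_{\mathbb T}(p_i(s),\gamma p_j(s)).$$
Each of these functions is either constant for $s\ge t_0$ or tends to infinity. Only finitely many of them satisfy $D_{ij\gamma}(t_0)\le2$. So all sufficiently large $t\ge t_0+3$ have the following property.

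> $(*)$ If $D_{ij\gamma}(t)=0$, then either $D_{ij\gamma}(s)=0$ for all $s\ge t_0$, or $D_{ij\gamma}(s)>2$ both for $s=t_0$ and for all large $s$.

Fix such a $t$, and write $p=p(t)$ and $\lambda=\lambda_p$. The triples with $D_{ij\gamma}(t)=0$ are finite in number, and they give all the inequalities of $M^p$ that involve $K(a)$.

Let $s=t_0$, or let $s$ be large. We claim that $\lambda\rho'(s)\in Y_{\lambda a}$.

This element is comparable to $\lambda\rho(s)\in Y_{\lambda a}$. By Lemma 3.1(3), we can check the move between them separately on each cluster of $\lambda\rho(s)$ in $M^p$.

- If the cluster contains no index of $K(a)$, every move of it stays in $Y_{\lambda a}$.
- Suppose it contains $i\in K(a)$. Every other member $j$, with its translating element $\gamma$, satisfies $D_{ij\gamma}(t)=0$ and $D_{ij\gamma}(s)\le2$. By $(*)$, $D_{ij\gamma}(s)=0$. So the whole cluster stays put, or the whole cluster crosses one band. Its piece is different from the piece $p_i$, so it has trivial stabilizer in $M^p$. There is therefore only one move with this position. That move is realized in $Y_{\lambda a}$, because the coordinates in $K(a)$ stay on their lines.

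This proves the claim. By Lemma 5.4, $\lambda\rho'$ carries $\lambda a$ from time $t_0$ on.

By Lemma 5.3(1), there is a unique $a_t\in Q_{\rho'(t)}$ with $\lambda a_t=\lambda a$. By Lemma 5.3(3), both $\rho'(t-1)$ and $\rho'(t+1)$ lie in $Y_{a_t}$.

Thus $a_t$ and $a_{t+1}$ both lie in $Q_{\rho'(t)}\cap Q_{\rho'(t+1)}$. Localization at the midpoint of $p(t)$ and $p(t+1)$ factors through localization at either end. So $a_t$ and $a_{t+1}$ both have the same image there as $a$. By Lemma 5.3(4), $a_t=a_{t+1}$. Their common value is $a'$. ∎

**Lemma 5.7.** *Adjacent rays satisfy $u(\rho)=u(\rho')$.*

*Proof.* Write $u=u(\rho)$ and $u'=u(\rho')$. Lemma 5.6 gives an element $\le u'$ with the type of $u$, and an element $\le u$ with the type of $u'$. So $K(u)=K(u')$, and these two elements are $u'$ and $u$.

For large $t$, put $x=\rho(t)$ and $y=\rho'(t)$. We conclude that $u$ and $u'$ have the same localization at $p(x)$, and also at $p(y)$.

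Since $y\in Y_{u'}$, the first equality and Lemma 5.3(3) give $y\in Y_u$. So $u,u'\in Q_y$. The second equality and Lemma 5.3(1) give $u=u'$. ∎

### 5.3. Joins

For each $a\ne0$, choose a ray $\rho_a(t)=(\alpha^a_t,\omega^a)$ that carries $a$ and has constant second component. It is geodesic. Only the indices in $K(a)$ move, so $u(\rho_a)=a$. Let $\beta_a$ be its Busemann function.

**Lemma 5.8.**

1. *If $\rho$ eventually carries $a$, then it eventually descends $\beta_a$.*
2. *If $a\le b$, then $\rho_b$ eventually descends $\beta_a$.*
3. *If $\rho$ eventually descends $\beta_a$, then $a\le u(\rho)$.*

*Proof.* For the first assertion, write $\rho(t)=(\alpha_t,\omega_t)$ for large $t$. By (F), the distances from $\alpha_s$ to $\alpha_s^a$ are bounded by some constant $C$.

Starting from $\rho(t)$, keep advancing the first component while moving the second to $\omega^a$. At a large time $s$, move $\alpha_s$ to $\alpha^a_s$. This gives $d(\rho(t),\rho_a(s))\le s-t+C$, so $\beta_a(\rho(t))+t\le C$.

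For the second, take a configuration that witnesses $a\le b$. By an isotopy along the collars, put all points of $K(b)$ in black pieces. Then slide them forward piece by piece, preserving their collar coordinates and fixing the other points. The resulting ray carries both $a$ and $b$. By (F) it stays at bounded distance from $\rho_b$. The first assertion now implies that $\beta_a(\rho_b(t))+t$ is bounded.

For the third, Lemmas 2.2 and 5.7 give a ray $\rho'$ that starts at $\rho_a(0)$, descends $\beta_a$, and satisfies $u(\rho')=u(\rho)$. For each $t$ and all large $s$, we have $d(\rho'(t),\rho_a(s))=s-t$.

So $\rho'|_{[0,t]}$ extends to a walk of length $s$ from $\rho_a(0)$ to $\rho_a(s)$. Every index in $K(a)$ must advance at every step of this walk. By Lemma 5.4, $\rho'$ carries $a$. Hence $a\le u(\rho')=u(\rho)$. ∎

*End of the proof of Theorem 5.1.* Let $a_1,\dots,a_r\in Q$ be nonzero and pairwise bounded, and put $\mathcal B=\{\beta_{a_1},\dots,\beta_{a_r}\}$. By Lemma 5.8(2), any two of these functions are descended by a common ray.

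Let $\rho$ be the ray given by Lemma 2.3, and put $c=u(\rho)$. By Lemma 5.8(3), $c$ is an upper bound of all the $a_k$.

Let $b$ be any upper bound of all the $a_k$. A tail of $\rho_b$ descends $\mathcal B$. By Lemmas 2.2 and 5.7, there is a ray $\rho'$ from $\rho(0)$ that descends $\mathcal B$ and satisfies $u(\rho')=b$.

By Lemma 5.8(1), $\rho$ eventually descends $\beta_c$. By the choice of $\rho$, so does $\rho'$. Lemma 5.8(3) gives $c\le b$. So $c$ is the join of $a_1,\dots,a_r$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Write $O=\Sigma/G=H/\Gamma$, where $H$ is the universal cover of $\Sigma$. The space $M=M_n(H,\Gamma)$ covers $M_n(\Sigma,G)$, so it suffices to treat $M$.

*Compact orbifolds with nonempty boundary.* These are covered by Theorem 4.1 if $\Gamma$ is finite, and by Theorem 5.1 otherwise.

*Noncompact orbifolds.* Consider a map $S^k\to M$ with $k\ge2$. All its coordinates project into a compact connected suborbifold $O'\subset O$ with nonempty boundary. The map lifts to the orbit configuration space of the universal cover of $O'$. It is null-homotopic there by the previous case, and hence it is null-homotopic in $M$.

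*Closed orbifolds.* Suppose $O$ is not a sphere with three cone points. Since $H$ is a plane, $O$ has positive genus or at least four cone points. So it contains a simple closed curve that bounds no disc with at most one cone point.

Take two parallel bands along this curve. Colour the annulus between them white and the rest black. Each piece of the lifted splitting is the universal cover of a compact suborbifold with nonempty boundary and infinite fundamental group. Theorem 5.1 verifies the hypotheses of Corollary 3.2, so $M$ is aspherical.

*Three cone points of order $m$, with $n\ge4$.* Consider
$$Z=\big(\operatorname{Conf}_n(\mathbb P^1)\times\operatorname{Conf}_3(\mathbb P^1)\big)/PGL_2(\mathbb C).$$
Give it an orbifold structure of order $m$ along the divisors where one of the $n$ points equals one of the three points. Normalizing the three points identifies $Z$ with the orbifold $M/\Gamma^n$.

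Forgetting the three points makes $Z$ a bundle over the aspherical moduli space $\mathcal M_{0,n}$. The fibre is the configuration orbifold of three points on a sphere with $n$ cone points of order $m$. It is aspherical by the previous case. So $Z$ is aspherical, and hence so is $M$. ∎

*Proof of Corollary B.* The two complements are $M_n(E,\pm1)$ and $M_n(E\setminus\{0\},\pm1)$. The orbifold $E/{\pm1}$ has four cone points, and $(E\setminus\{0\})/{\pm1}$ is noncompact. Theorem A applies to both.

For a root system $\Phi$ of type $B_n$ or $D_n$, the regular orbit space of type $\Phi^{(1,1)}$ is covered by
$$\{(\tau,z,w)\in\mathbb C\times\mathbb C^n\times\mathbb C:\ \operatorname{Im}\tau>0,\ \ \alpha(z)\notin\mathbb Z+\tau\mathbb Z\ \text{ for all }\alpha\in\Phi\}.$$
Write $z=x+\tau y$ with $x,y\in\mathbb R^n$. This exhibits the space as the product of a contractible space with a covering of the corresponding elliptic complement. So it is aspherical. ∎
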